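\documentclass[12pt,a4paper]{amsart}
\usepackage[top=35mm, bottom=35mm, left=30mm, right=30mm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ep}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Discrete spectrum for flows without fixed points]{Discrete spectrum for flows without fixed points on the two-torus: a sharp arithmetic criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the finite systems of eigenvalues of ergodic smooth area-preserving flows without fixed points on $\T^2$, a problem going back to von Neumann and Kolmogorov.

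Rationally independent numbers $\lambda_1,\dots,\lambda_d$ are eigenvalues of such a flow if and only if their ratios have uniform exponent of simultaneous approximation equal to $1$. In that case the flow can be chosen isomorphic to the linear flow on $\T^d$ with these frequencies. We also find the critical exponent in the analytic and Gevrey classes, and show that every non-cyclic countable torsion-free abelian group is isomorphic to the group of eigenvalues of an analytic flow of this kind with discrete spectrum.
\end{abstract}

\subjclass[2020]{Primary 37A30; Secondary 37E35, 11J13}
\keywords{discrete spectrum, time change, equicontinuity in the mean, uniform Diophantine approximation}
\maketitle

\section{Introduction}

An ergodic flow with discrete spectrum is determined by its eigenvalues. Which eigenvalues occur in classical systems is one of the oldest questions of ergodic theory \cite{vN,K54}.

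The first nontrivial case is that of ergodic area-preserving flows without fixed points on $\T^2$. These are the time changes of irrational linear flows. Kolmogorov \cite{K53} showed that an analytic time change with Diophantine slope is conjugate to a linear flow, and in \cite{K54} he asked what the spectrum can be in general. Shklover \cite{Shk} found analytic examples with continuous spectrum, and Fayad, Katok and Windsor \cite{FKW} found examples with mixed spectrum. The strongest results on eigenvalues that we know of are due to Guenais and Parreau \cite[Th\'eor\`emes 3 and 4]{GP}. They constructed analytic time changes with infinitely many independent eigenvalues, and others which are isomorphic to a different linear flow on $\T^2$, or to a translation flow on a solenoid. Their examples with discrete spectrum thus have at most two independent frequencies, and they give no criterion for prescribed numbers to be eigenvalues. For diffeomorphisms, where there is much more freedom, discrete spectrum with any finite number of frequencies was obtained by Anosov and Katok \cite{AK}, and in the analytic class by Banerjee and Kunde \cite{BK}.

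\medskip

In another line of work, discrete spectrum is described by the mean distance between orbits. It is equivalent to bounded complexity for the averaged metrics, and to equicontinuity in the mean on sets of large measure. See \cite{VZP,HLTXY} for transformations, and Yu, Zhang and Zhang \cite{YZZ} for amenable groups. The argument of \cite[Section 2]{YZZ} passes back and forth between closeness of two translates of a function, averaged over space, and closeness of two orbits, averaged over time. A similar exchange of averages appears in Lemma \ref{mean} of the present paper.

\medskip

We consider the following questions, which are recalled in \cite[Section 1.2]{GP}. Which numbers can be eigenvalues of one smooth time change of a linear flow on $\T^2$? Which translation flows are factors of such a time change, and which are isomorphic to one? For finitely many frequencies we give a complete answer.

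\medskip

Write $|\cdot|$ for Euclidean and operator norms, $\|x\|$ for the distance from $x$ to $0$ in $\T^d=\R^d/\Z^d$, and $e(x)=\exp(2\pi ix)$. By a \emph{time change} we mean the flow $(\phi_t)$ on $\T^2$ given by
$$\dot z=\omega/\rho(z),$$
where $\omega\in\R^2$ has rationally independent coordinates and $\rho>0$ is a $C^\infty$ function with integral $1$. It preserves $\mu=\rho\,dz$ and is ergodic. Every ergodic smooth flow on $\T^2$ which has no fixed point and preserves a smooth area form is a time change in suitable coordinates \cite[Chapter 16]{CFS}. The time change is of \emph{Gevrey class} $G^s$, $s\ge1$, if for some $C$ and all $r$ the derivatives of $\rho$ of order $r$ are bounded by $C^{r+1}(r!)^s$. So $G^1$ means real-analytic. A real number $\lambda$ is an \emph{eigenvalue} if $f\circ\phi_t=e(\lambda t)f$ for some nonzero $f\in L^2(\mu)$ and all $t$. Isomorphisms are measure-theoretic.

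For $\lambda\in\R^d\setminus\{0\}$ and $Q\ge1$ put
$$\Delta_\lambda(Q)=Q\cdot\min\{\dist(v,\R\lambda): v\in\Z^d,\ 0<|v|\le Q\}.$$

Here is our main theorem.

\begin{thm}\label{main}
Let $d\ge2$ and let $\lambda=(\lambda_1,\dots,\lambda_d)$ have rationally independent coordinates. These four conditions are equivalent:
\begin{enumerate}
\item The flow $x\mapsto x+t\lambda$ on $\T^d$ is isomorphic to a time change.
\item $\Z\lambda_1+\dots+\Z\lambda_d$ is the group of eigenvalues of a time change.
\item $\lambda_1,\dots,\lambda_d$ are among the eigenvalues of a time change.
\item $\Delta_\lambda(Q)=O(Q^\ep)$ for every $\ep>0$.
\end{enumerate}
Moreover, for every $s\ge1$:
\begin{enumerate}
\item[(5)] If (3) holds in the class $G^s$, then $\Delta_\lambda(Q)=O((\log Q)^s)$.
\item[(6)] If $\Delta_\lambda(Q)=O((\log Q)^{s'})$ for some $s'<s$, then (1) holds in the class $G^s$.
\end{enumerate}
\end{thm}

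Condition (4) says that the uniform exponent of simultaneous approximation of $(\lambda_2/\lambda_1,\dots,\lambda_d/\lambda_1)$ takes its largest possible value, $1$. It always holds for $d=2$. For $d\ge3$ it fails for almost every $\lambda$, and it forces all the ratios $\lambda_i/\lambda_j$, $i\neq j$, to be Liouville numbers (see Lemma \ref{planes}). Yet for every $d$ there are vectors, among the singular vectors of Khintchine and Jarn\'{\i}k \cite{Kh,Jar}, for which $\Delta_\lambda$ grows as slowly as one wishes.

Our second theorem shows that the algebraic structure of the spectrum is subject to no restriction beyond the obvious ones.

\begin{thm}\label{groups}
Let $\Gamma$ be a countable torsion-free abelian group, not isomorphic to $\{0\}$ or $\Z$. There is a time change, with $\rho$ entire, which has discrete spectrum and whose group of eigenvalues is isomorphic to $\Gamma$.
\end{thm}

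In particular, an analytic flow without fixed points on $\T^2$ can have discrete spectrum with three, with any larger number, or with infinitely many independent frequencies. We do not decide the borderline cases between (5) and (6). Groups that are not finitely generated are treated only up to abstract isomorphism.

We use three known devices. Our flows are limits of conjugates of linear flows, as in \cite{AK}. Discontinuous transfer functions are replaced by trigonometric polynomials, in the spirit of \cite{KLR,GP}. Finally, we use the planes spanned by consecutive best approximations, a classical tool (see \cite{DS}).

\medskip

Section 2 derives the arithmetic obstruction and gives a criterion for isomorphism in terms of the mean metric. Theorem \ref{main} is proved in Section 3 and Theorem \ref{groups} in Section 4.

\section{Eigenvalues and equicontinuity in the mean}

\emph{Throughout this section a time change $(\phi_t)$ is fixed.} Our first goal is the following obstruction.

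\begin{thm}\label{obstruction}
Suppose that the coordinates of $\lambda\in\R^d\setminus\{0\}$ are eigenvalues of $(\phi_t)$. Then $\Delta_\lambda(Q)=O(Q^\ep)$ for every $\ep>0$. If $(\phi_t)$ is of class $G^s$, then $\Delta_\lambda(Q)=O((\log Q)^s)$.
\end{thm}

Eigenfunctions need not be continuous. Continuity in the mean is an adequate substitute, and we obtain it by exchanging space and time averages.

\begin{lem}\label{mean}
Let $f:\T\to\T^d$ be measurable and $\eta>0$. There is $c>0$ such that, whenever $M\in\N$ and $M|\beta|\le c$, the inequality
$$\frac1M\sum_{m=0}^{M-1}\|f(x+m\beta)-f(x)\|<\eta$$
holds on a set of $x$ of positive measure.
\end{lem}
\begin{proof}
By continuity of translation in $L^1$, there is $c>0$ with $\int\|f(x+u)-f(x)\|\,dx<\eta$ for $|u|\le c$. Then the left-hand side has integral less than $\eta$.
\end{proof}

We use the Kusmin--Landau inequality \cite{Mor} in this form. If the consecutive differences of a finite real sequence $(g_m)$ are monotone and lie in $[n+\theta,n+1-\theta]$, where $n\in\Z$ and $0<\theta\le1/2$, then $|\sum_m e(g_m)|\le1/\theta$.

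\begin{lem}\label{poly}
Let $P$ be a real polynomial of degree at most $r$, $r\geq1$, whose values at $0,\dots,M-1$ lie in an interval of length $V$. Put $g_m=\sum_{0\le j<m}P(j)$ and suppose that $\sum_{m=0}^{M-1}\|g_m\|\le\eta M$, where $\eta>0$. Then
$$\|P(m)\|\le\theta:=\frac{r(V+2)}{\eta M}$$
for at least $(1-8\eta)M$ integers $m\in[0,M)$.
\end{lem}
\begin{proof}
We may assume $\theta\le1/2$. Split $[0,M)$ into at most $r$ intervals on which $P$ is monotone. In each of them, the integers with $\|P(m)\|\ge\theta$ form at most $V+2$ blocks of consecutive integers on which the integer part of $P$ is constant. The Kusmin--Landau inequality applies to each block. Hence
$$(1-2\pi\eta)M\le\Big|\sum_{m=0}^{M-1}e(g_m)\Big|\le\#\{m:\|P(m)\|<\theta\}+\frac{r(V+2)}\theta .$$
The last term equals $\eta M$, and $2\pi+1<8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{obstruction}]
The return map to $\T\times\{0\}$ is the rotation by $\alpha=\omega_1/|\omega_2|$, and the return time is
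$$\varphi(x)=\int_0^{1/|\omega_2|}\rho((x,0)+u\omega)\,du.$$
This function is $C^\infty$, and of class $G^s$ if $\rho$ is. By the usual description of the eigenvalues of a special flow, there is a measurable $f:\T\to\T^d$ with $f(x+\alpha)=f(x)+\varphi(x)\lambda$ a.e. Let $\eta=1/(10d)$, and let $c$ be given by Lemma \ref{mean} for $f$ and $\eta/2$.

Let $Q$ be large and let $p/q$ be the last convergent of $\alpha$ with $q\le Q$. Then $\beta=q\alpha-p$ satisfies $|\beta|<1/Q$. Put $\tau(x)=\sum_{0\le j<q}\varphi(x+j\alpha)$. The Denjoy--Koksma inequality \cite[Chapter VI]{Her} states that
\begin{equation}\label{DK}
\Big|\tau(x)-q\int\varphi\Big|\le\operatorname{Var}\varphi\quad\text{for all }x.
\end{equation}
For a.e.\ $x$ and all $m\geq0$ we have $f(x+m\beta)-f(x)=\lambda\sum_{0\le j<m}\tau(x+j\beta)$. So for any positive integer $M\le cQ$ we can fix $x$ with
\begin{equation}\label{small}
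\frac1M\sum_{m=0}^{M-1}\Big\|\lambda\sum_{0\le j<m}\tau(x+j\beta)\Big\|<\frac\eta2 .
\end{equation}

Let $P$ be the Taylor polynomial of order $r-1$ of $u\mapsto\tau(x+u\beta)$ at $0$. On $[0,M]$ its error is at most
\begin{equation}\label{taylor}
Q\,\frac{\sup|\varphi^{(r)}|}{r!}\Big(\frac MQ\Big)^r .
\end{equation}
In the smooth case, given $0<\ep<1$, take $r=\lceil4/\ep\rceil$ and $M=\lfloor Q^{1-\ep}\rfloor$. If $\sup|\varphi^{(r)}|\le C^{r+1}(r!)^s$ for all $r$, take instead $r=\lceil4\log Q\rceil$ and $M=\lfloor c'Q/r^{s-1}\rfloor$, where $c'=\min\{c,1/(3C)\}$. In both cases \eqref{taylor} is $O(Q^{-3})$.

By \eqref{DK} and \eqref{small}, Lemma \ref{poly} applies to each $\lambda_iP$, with $V$ independent of $Q$. Since $8\eta d<1$, some $m$ is good for all $i$. Then $t=P(m)$ satisfies $\|t\lambda\|=O(r/M)$ and $t=q\int\varphi+O(1)$. As $q\to\infty$ with $Q$, an integer vector $v$ nearest to $t\lambda$ satisfies $0<|v|\le C'Q$, with $C'$ constant. Thus $\Delta_\lambda(C'Q)=O(rQ/M)$. This is $O(Q^\ep)$ in the first case and $O((\log Q)^s)$ in the second.
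\end{proof}

We turn to the tools for the constructions. These will first produce a factor map onto a translation flow, and the difficulty is to exclude a continuous part of the spectrum. For $t>0$ consider the mean metric
$$\overline{\mathrm d}_t(z,z')=\frac1t\int_0^t\|\phi_uz-\phi_uz'\|\,du.$$
The next lemma is a version, relative to a given factor, of the equivalence between discrete spectrum and equicontinuity in the mean. Compare \cite[Theorem 2.6]{YZZ}.

\begin{lem}\label{criterion}
Let $K$ be a compact abelian group with an invariant metric and a translation flow. Let $\pi:\T^2\to K$ be a Borel map which intertwines the flows on an invariant set of full measure. These conditions are equivalent:
\begin{enumerate}
\item For every $\ep>0$ there is a Borel map $G:K\to\T^2$ with $\mu\{z:\|G(\pi z)-z\|>\ep\}<\ep$.
\item For every $\ep>0$ there are $\delta>0$ and a set $Y$ with $\mu(Y)>1-\ep$ such that $\overline{\mathrm d}_t(z,z')\le\ep$ for all $t>0$ and all $z,z'\in Y$ with $\dist(\pi z,\pi z')<\delta$.
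\item $\pi$ is one-to-one on a set of full measure.
\end{enumerate}
\end{lem}
\begin{proof}
$(1)\Rightarrow(2)$ Put $\iota(z)=(e(z_1),e(z_2))$, so that $\|z-z'\|\le|\iota(z)-\iota(z')|$. By (1) and the density of continuous functions in $L^1(\pi_*\mu)$, there is a continuous $F:K\to\mathbb C^2$ with $\int|\iota-F\circ\pi|\,d\mu<\ep^2/3$. By the maximal ergodic inequality, all time averages of $|\iota-F\circ\pi|$ are at most $\ep/3$ on a set $Y$ with $\mu(Y)>1-\ep$. We take $Y$ inside the given invariant set. Choose $\delta$ so that the values of $F$ at $\delta$-close points are $\ep/3$-close. The flow on $K$ is isometric, so (2) follows from the triangle inequality.

$(2)\Rightarrow(3)$ Let $Y_n$ correspond to $\ep=2^{-n}$. Letting $t\to0$, we see that points of $Y_n$ with the same image are $2^{-n}$-close. Hence $\pi$ is one-to-one on $\liminf Y_n$.

$(3)\Rightarrow(1)$ Take for $G$ a Borel inverse of $\pi$.
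\end{proof}

We write $\partial_\omega$ for the derivative along the vector $\omega$.

\begin{lem}\label{limit}
Suppose that smooth maps $f_n:\T^2\to\T$ converge a.e.\ to $f$, and that $\partial_\omega f_n\to\lambda\rho$ uniformly, where $\lambda\in\R$. Then $f\circ\phi_t=f+t\lambda$ for all $t$, on an invariant set of full measure.
\end{lem}
\begin{proof}
For all $z$ and $t$ we have $f_n(\phi_tz)-f_n(z)=\int_0^t(\partial_\omega f_n/\rho)(\phi_uz)\,du\to t\lambda$. So the set of convergence is invariant, and the identity holds on it.
\end{proof}

Finally, let $S:\T^2\to\R$ be smooth, let $\omega'\in\R^2$, and suppose that $1+\partial_{\omega'}S\ge1/2$. The map $h(z)=z+S(z)\omega'$ is homotopic to the identity and has Jacobian $1+\partial_{\omega'}S$. It is therefore a diffeomorphism of $\T^2$, and
\begin{equation}\label{lip}
\operatorname{Lip}(h^{-1})\le2(1+|\omega'|\sup|\nabla S|).
\end{equation}

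\section{Proof of Theorem \ref{main}}

The implications $(1)\Rightarrow(2)\Rightarrow(3)$ are clear. Theorem \ref{obstruction} gives $(3)\Rightarrow(4)$ and (5). It remains to prove $(4)\Rightarrow(1)$ and (6). For $d=2$ take $\omega=\lambda$ and $\rho=1$.

\emph{For the rest of this section $d\ge3$, condition (4) holds and, after rescaling time, $|\lambda|=1$.} Fix $0<\ep<1/10$ and a nondecreasing unbounded function $\Phi\ge\max\{1,\Delta_\lambda\}$ with $\Phi(Q)=Q^{o(1)}$. For (6) we may assume $s'>0$, and we take $\Phi(Q)=C(1+\log Q)^{s'}$ and $\ep$ so small that $s'(1+3\ep)<s$. Implied constants never depend on the indices $k$ and $n$. The image in $\T^d$ of a rational subspace $W\subset\R^d$ is denoted by $\overline W$.

\medskip

We first turn (4) into a chain of rational planes.

\begin{lem}\label{planes}
There are rational planes $P_k\subset\R^d$ and increasing numbers $Q_k\to\infty$ $(k\ge0)$, and primitive integer vectors $v_k\in P_{k-1}\cap P_k$ $(k\ge1)$, such that, with $q_k=|v_k|$ and $H_k=2\Phi(Q_k)$:
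\begin{enumerate}
\item $P_k\cap\Z^d$ has covolume at most $H_k$, and $|v_k-q_k\lambda|\le H_k/Q_k$.
\item $P_k^\perp$ is spanned by integer vectors of length $O(H_k)$.
\item If $u\in\Z^d$, $u\cdot v_k=0$ and $|u|<q_k/H_{k-1}$, then $u\perp P_{k-1}$.
\item $H_{k-1}=q_k^{o(1)}$, \ $Q_{k-1}\le q_k\le H_k^{1+o(1)}$ \ and \ $H_k=Q_k^{o(1)}$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $\delta(v)=\dist(v,\R\lambda)$. The step function $\Delta_\lambda(Q)/Q$ is positive and nonincreasing, and it tends to $0$. Let $X_1=1$, and let $X_2<X_3<\cdots$ be its points of discontinuity. Let $x_i$ attain the minimum for $Q=X_i$, with $x_i\cdot\lambda\ge0$. Then $x_i$ is primitive, $|x_i|=X_i$, and letting $Q\uparrow X_{i+1}$ gives $X_{i+1}\delta(x_i)\le\Phi(X_{i+1})$. The vectors $x_i,x_{i+1}$ span a plane $F_i$, and
$$|x_i\wedge x_{i+1}|\le X_{i+1}\delta(x_i)+X_i\delta(x_{i+1})\le2\Phi(X_{i+1}).$$
Since $x_i/X_i\to\lambda$ and $\lambda$ lies in no rational plane, $(F_i)$ is not eventually constant. Put $i_0=1$, and let $i_1<i_2<\cdots$ be the indices with $F_i\ne F_{i-1}$. Set $P_k=F_{i_k}$, $v_k=x_{i_k}$ and $Q_k=X_{i_k+1}$. As $|v_k-q_k\lambda|\le2\delta(v_k)$, we get (1).

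The lattices $P_k^\perp\cap\Z^d$ and $P_k\cap\Z^d$ have the same covolume, and nonzero integer vectors have length at least $1$. So (2) follows from Minkowski's second theorem.

Complete $v_k$ to a basis $(v_k,w)$ of $P_{k-1}\cap\Z^d$. Then $\dist(w,\R v_k)\le H_{k-1}/q_k$. For $u$ as in (3) we get $|u\cdot w|<1$, so $u\cdot w=0$. This proves (3).

Clearly $Q_{k-1}\le q_k$, and the first and last claims of (4) follow from $\Phi(Q)=Q^{o(1)}$. Since $P_k\ne P_{k-1}$, one of the vectors in (2) is not orthogonal to $P_{k-1}$. By (3), $q_k=O(H_{k-1}H_k)$. Hence $q_k\le H_k^{1+o(1)}$.
\end{proof}

In particular $\log H_{k-1}=o(\log H_k)$ and $\log Q_{k-1}=o(\log Q_k)$. Next we parametrize all the tori $\overline{P_k}$ by $\T^2$. This will determine $\omega$.

\begin{lem}\label{matrices}
There are integer $d\times2$ matrices $A_k$ mapping $\Z^2$ onto $P_k\cap\Z^d$, nonzero integer linear forms $\ell_k$ on $\R^2$, integer vectors $b_k\in P_{k-1}+P_k$, and $\omega\in\R^2$ with rationally independent coordinates, such that:
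\begin{enumerate}
\item $A_kz=A_{k-1}z+\ell_k(z)b_k$, and $b_k=\beta_kv_k+b_k'$ with $|\beta_k|\le1$ and $|b_k'|\le2H_k/q_k$.
\item For large $k$, both $A_k$ and $A_k^{-1}:P_k\to\R^2$ have norm at most $H_k^3$, and $|\ell_k|\le q_kH_{k-1}^3$.
\item $|\ell_k(\omega)|+|A_k\omega-\lambda|\le Q_k^{-1+o(1)}$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose any $A_0$ mapping $\Z^2$ onto $P_0\cap\Z^d$. Given $A_{k-1}$, let $p_k=A_{k-1}^{-1}v_k$, a primitive vector. Put $\ell_k(z)=\det(p_k,z)$ and choose $p_k'\in\Z^2$ with $\ell_k(p'_k)=1$. Complete $v_k$ to a basis $(v_k,w_k)$ of $P_k\cap\Z^d$ and put $b_k=w_k-A_{k-1}p_k'$. Then $\dist(b_k,\R v_k)\le(H_k+H_{k-1})/q_k$. After adding an integer multiple of $v_k$ to $w_k$, the vector $b_k$ decomposes as in (1). The matrix $A_k$ defined by (1) sends $(p_k,p_k')$ to $(v_k,w_k)$, as required.

The two singular values of $A_k$ have product at least $1$, so $|A_k^{-1}|\le|A_k|$. Thus $|\ell_k|=|p_k|\le q_k|A_{k-1}|$ and
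$$|A_k|\le|A_{k-1}|(1+q_k^2+2H_k)\le|A_{k-1}|H_k^{2+o(1)}.$$
This gives (2), because $\sum_{j<k}\log H_j=o(\log H_k)$.

The matrix $A_k$ sends $p_k/q_k$ to $v_k/q_k$ and $p_{k+1}/q_{k+1}$ to $v_{k+1}/q_{k+1}$. Both images are within $Q_k^{-1+o(1)}$ of $\lambda$. By (2), $p_k/q_k$ converges to some $\omega$, and $|\omega-p_k/q_k|\le Q_k^{-1+o(1)}$. As $\ell_k(p_k)=0$, we obtain (3).

Suppose that $\omega$ were a real multiple of an integer vector. The numbers $\ell_k(\omega)$ would lie in a discrete subgroup of $\R$, and so would vanish for large $k$. Then $A_k\omega$ would be eventually constant, so $\lambda=A_k\omega\in P_k$, which is impossible.
\end{proof}

We need a standard transference estimate. In each dimension fix an even real Schwartz function $\kappa$ with integral $1$ whose Fourier transform is supported in the unit ball.

\begin{lem}\label{transfer}
There is $C_0=C_0(d)$ with the following property. Let $W\subset\R^d$ be a rational subspace, $x\in\T^d$ and $T>0$. If $u\cdot x=0$ in $\T$ for all $u\in W^\perp\cap\Z^d$ with $|u|\le T$, then $\dist(x,\overline W)\le C_0/T$.
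\end{lem}
\begin{proof}
The function $f=\dist(\cdot,\overline W)$ is $1$-Lipschitz and $\overline W$-invariant. So $f_T=\int f(\cdot-w/T)\kappa(w)\,dw$ is uniformly within $O(1/T)$ of $f$, and its frequencies lie in $W^\perp$ and have length at most $T$. Hence $f_T(x)=f_T(0)$, while $f(0)=0$.
\end{proof}

The isomorphism will be the limit of maps $A_nz+\lambda\sum_{k\le n}\Psi_k(\ell_kz)$. Their increments are $yb_k+\Psi_k(y)\lambda$, with $y=\ell_kz\in\T$. We now describe which increments can be produced by a trigonometric polynomial $\Psi_k$ of low degree.

Let $B=B(d)\geq1$ be a constant, to be specified in Lemma \ref{block}, and put
$$L_k=H_{k-1}^B,\qquad N_k=\lceil(1+|b_k'|)L_k\rceil,\qquad D_k=\{j/N_k:0\le j<N_k\}.$$
For $y\in[0,1)$ let $\bar y$ be the largest element of $D_k$ not exceeding $y$. Let $\cC_k$ be the circle $\overline{\R v_k}$. Call $\xi_k:D_k\to\T^d$ \emph{admissible} if $\xi_k(y)\in yb_k+\cC_k$ for all $y\in D_k$.

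\begin{lem}\label{smooth}
For all large $k$ and every admissible $\xi_k$ there is a real trigonometric polynomial $\Psi_k$ such that $\sup|\Psi_k|=O(q_k)$, the frequencies of $\Psi_k\circ\ell_k$ have length at most $H_k^{1+3\ep}$, and
\begin{equation}\label{approx}
\|yb_k+\Psi_k(y)\lambda-\xi_k(\bar y)\|\le2/L_k
\end{equation}
for $y\in[0,1)$ outside a set of measure at most $2H_k^{-\ep}$.
\end{lem}
\begin{proof}
Write $\xi_k(\bar y)=\bar yb_k'+t(\bar y)v_k$ with $0\le t(\bar y)<1$. Define a $1$-periodic function by $F(y)=q_k(t(\bar y)-\beta_ky)$ on $[0,1)$. Then $|F|\le2q_k$ and
$$yb_k+F(y)v_k/q_k=\xi_k(\bar y)+(y-\bar y)b_k'.$$
The last term has length at most $1/L_k$. Replacing $v_k/q_k$ by $\lambda$ costs at most $2H_k/Q_k=o(1/L_k)$.

Put $R=N_kH_k^{2\ep}$ and $\Psi_k(y)=\int F(y-u/R)\kappa(u)\,du$. This is a trigonometric polynomial of degree at most $R$, bounded by $O(q_k)$, and
$$R|\ell_k|\le2(q_k+2H_k)L_kH_{k-1}^3H_k^{2\ep}\le H_k^{1+2\ep+o(1)}.$$
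Suppose that $y$ is at distance more than $H_k^{-\ep}/N_k$ from $N_k^{-1}\Z$. Then $u\mapsto F(y-u/R)$ is affine for $|u|\le H_k^\ep$. Since $\kappa$ is even,
$$|\Psi_k(y)-F(y)|\le4q_k\int_{|u|>H_k^\ep}|\kappa(u)|\,du=o(1/L_k).\qedhere$$
\end{proof}

Let $\xi_k^0(y)$ be a point of $yb_k+\cC_k$ nearest to $0$, and let $a_k=\max_{D_k}\|\xi_k^0\|$. The choice $\xi_k=\xi_k^0$ would suffice for a factor map. To get an isomorphism we change it at a few indices, so that the later increments can be read off from their sum.

\begin{lem}\label{block}
For a suitable $B=B(d)$ and every large $n$ there exist a finite set $J_n$ of indices $k>n$, admissible maps $\xi_k$ $(k\in J_n)$, a number $\delta_n>0$, a Borel set $E_n\subset\T^d$ and a Borel map $\Theta_n:\T^d\to\T^2$ such that, as $n\to\infty$:
\begin{enumerate}
\item $1/L_{n+1}+\sum_{k>n,\,k\notin J_n}a_k=o(\delta_n)$.
\item $\sum_{k\in J_n}\max\|\xi_k\|\to0$, and the Haar measure of $E_n$ tends to $0$.
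\item If $x\notin E_n$, $w\in\T^2$, $y_k\in D_k$ and $\|x-A_nw-\sum_{k\in J_n}\xi_k(y_k)\|\le\delta_n$, then $\|\Theta_n(x)-w\|\le2H_n^{-6}$.
\end{enumerate}
\end{lem}
\begin{proof}
\emph{Step 1: the constant $B$.} Let $W_0\subset\dots\subset W_r=\R^d$ be subspaces whose orthogonal complements are spanned by integer vectors of length at most $T$, where $T\ge2$. There is a splitting
\begin{equation}\label{split}
\Z^d=Z_0\oplus\dots\oplus Z_r,\qquad Z_0\oplus\dots\oplus Z_j=W_j\cap\Z^d,
\end{equation}
whose projections $\Pi_j$ have norm at most $T^c$, where $c=c(d)>0$. Indeed, Cramer's rule gives independent integer vectors $f_1,\dots,f_d$ of length $T^{O(1)}$ such that each $W_j$ is spanned by an initial segment of them. The lattice $\Z^d$ has a basis whose $i$-th vector is $\sum_{j\le i}t_{ij}f_j$ with $|t_{ij}|\le1$ \cite[Chapter I]{Cas}. The matrix of this basis and its inverse have norm $T^{O(1)}$, and all exponents depend only on $d$. We put $g=c+4$ and $B=3g^{d^2}$.

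\emph{Step 2: short relations.} Let $V_k(T)$ be the real span of the integer vectors of length at most $T$ in $P_k^\perp$. For fixed $T$ we have $V_k(T)=0$ for large $k$, since $v_k/q_k\to\lambda$.

Let $k$ be large and $T\le L_k$, so that $T<q_k/H_{k-1}$. By Lemma \ref{planes}(3), every integer vector of length at most $T$ orthogonal to $v_k$ lies in $V_{k-1}(T)$. Hence $V_k(T)\subset V_{k-1}(T)$, and Lemma \ref{transfer} gives
\begin{equation}\label{dense}
\dist(x,\cC_k)\le C_0/T\quad\text{for all }x\in\overline{V_{k-1}(T)^\perp}.
\end{equation}
For $T\le L_{n+1}$ let $I_n(T)=\{k>n:V_k(T)\ne V_{k-1}(T)\}$. This set has at most $d-2$ elements. It increases with $T$, because $k\in I_n(T)$ means that some integer vector of length at most $T$ is orthogonal to $P_{k-1}$ but not to $P_k$. If $k>n$ and $k\notin I_n(T)$, then $b_k\in P_{k-1}+P_k\subset V_{k-1}(T)^\perp$. So by \eqref{dense},
\begin{equation}\label{ak}
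a_k\le C_0/T\quad\text{for }k>n,\ k\notin I_n(T).
\end{equation}

\emph{Step 3: a gap between scales.} Put $T_i=H_n^{3g^i}$ for $0\le i\le d^2$, so that $T_{d^2}=L_{n+1}$. The integer $\sum_{k\in I_n(L_{n+1})}\dim V_k(T_i)$ is nondecreasing in $i$ and lies in $[0,(d-2)^2]$. It therefore takes the same value at some $T=T_i$ and at $T'=T_{i+1}=T^g$. Thus $V_k(T)=V_k(T')$ for $k\in I_n(L_{n+1})$. For $k=n$ both spaces equal $P_n^\perp$, by Lemma \ref{planes}(2). Neither sequence changes at any other index, so
$$V_k(T)=V_k(T')=:V_k\quad\text{for all }k\ge n.$$
Set $J_n=I_n(T')=\{k_1<\dots<k_r\}$ and $\delta_n=T/T'=T^{-c-3}$.

For $m\ge n$, apply \eqref{ak} with $m$ and $L_{m+1}$ in place of $n$ and $T$. It shows that at most $m-n+d-2$ indices $k>n$ have $a_k>C_0/L_{m+1}$. Also $L_{m+1}\ge2^{m-n}L_{n+1}$. So the terms of $(a_k)_{k>n}$, apart from the $d-2$ largest, have sum at most $2C_0/L_{n+1}$. Every term with $k\notin J_n$ is at most $C_0/T'$. Hence $\sum_{k>n,\,k\notin J_n}a_k\le dC_0/T'$, and (1) follows.

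\emph{Step 4: the maps $\xi_k$.} Let $W_0=P_n$ and $W_j=V_{k_j}^\perp$ for $1\le j\le r$. Then $W_r=\R^d$, $V_{k_j-1}^\perp=W_{j-1}$ and $b_{k_j}\in W_j$. Take the splitting \eqref{split}. Its projections are integer matrices, so they act on $\T^d$.

Define $\sigma:\T^d\to\overline{P_n}$ by rounding each coordinate to a nearest multiple of $1/n$, and then sending each grid point to a fixed nearest point of $\overline{P_n}$. By Lemma \ref{transfer} and the first observation of Step 2, $\sup_x\|x-\sigma(x)\|\to0$ as $n\to\infty$.

For $y\in D_{k_j}$ put $x_j(y)=y\,\Pi_jb_{k_j}\in\T^d$. Since $b_{k_j}-\Pi_jb_{k_j}\in W_{j-1}$, the point $x_j(y)-\sigma(x_j(y))$ lies in $yb_{k_j}+\overline{W_{j-1}}$. By \eqref{dense} at the scale $T'$, there is an admissible $\xi_{k_j}$ with
\begin{equation}\label{digits}
\|\xi_{k_j}(y)-x_j(y)+\sigma(x_j(y))\|\le C_0/T'\quad\text{for all }y\in D_{k_j}.
\end{equation}
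As $r\le d-2$, this gives the first half of (2).

\emph{Step 5: recovering $w$.} Let $E_n$ be the set of $x$ such that, for some $j\ge1$, a coordinate of $\Pi_jx$ is within $2T^{-3}$ of an odd multiple of $1/(2n)$. Each such coordinate is identically zero or uniformly distributed, and $T\ge n$. So $E_n$ has measure $O(nT^{-3})$, which completes (2). Define
$$\Theta_n(x)=A_n^{-1}\Pi_0\Big(x+\sum_{j=1}^r\sigma(\Pi_jx)\Big).$$
Here $A_n^{-1}\Pi_0$ is an integer $2\times d$ matrix of norm at most $T^{c+1}$.

Let $x,w,y_k$ be as in (3), and write $x_j=x_j(y_{k_j})$. By \eqref{digits},
$$x=A_nw+\sum_{j=1}^r(x_j-\sigma(x_j))+x',\qquad\|x'\|\le2\delta_n.$$
For $j\ge1$ the map $\Pi_j$ fixes $x_j$, and it annihilates $\overline{P_n}$ and the other $x_i$. Thus $\|\Pi_jx-x_j\|\le2T^{-3}$. Since $x\notin E_n$, we get $\sigma(\Pi_jx)=\sigma(x_j)$. Therefore $\Theta_n(x)=w+A_n^{-1}\Pi_0x'$, and the error is at most $2T^{-2}\le2H_n^{-6}$.
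\end{proof}

We can now build the flow.

\begin{proof}[Proof of $(4)\Rightarrow(1)$ and (6) in Theorem \ref{main}]
Fix a large $n_0$. Using Lemma \ref{block}(2), choose $n_0<n_1<n_2<\cdots$ so that, for $i\ge1$,
\begin{equation}\label{sparse}
n_{i+1}>\max J_{n_i}\quad\text{and}\quad\sum_{k\in J_{n_{i+1}}}\max\|\xi_k\|\le2^{-i}/L_{n_i+1}.
\end{equation}
For $k\in\bigcup_{i\ge1}J_{n_i}$ use the maps $\xi_k$ of Lemma \ref{block}. For all other $k>n_0$ use $\xi_k=\xi_k^0$. Then $\sum_k\max\|\xi_k\|<\infty$. Take $\Psi_k$ from Lemma \ref{smooth} and set
\begin{gather*}
S_n=\sum_{n_0<k\le n}\Psi_k\circ\ell_k,\qquad\rho_n=1+\partial_\omega S_n,\\
\pi_n(z)=A_nz+S_n(z)\lambda,\qquad h_n(z)=z+S_n(z)\omega.
\end{gather*}

The function $\rho_k-\rho_{k-1}=\ell_k(\omega)\,\Psi_k'\circ\ell_k$ has mean zero, and its frequencies have length at most $H_k^{1+3\ep}$. By Lemma \ref{matrices}(3), the moduli of its Fourier coefficients have sum at most $Q_k^{-1+o(1)}H_k^{O(1)}\le Q_k^{-1/2}$. These bounds do not depend on the choice of the $\xi_k$. So, if $n_0$ is large, $|\rho_n-1|\le1/2$ for all $n$, and $\rho_n$ converges in $C^\infty$ to a function $\rho$ with integral $1$. In the setting of (6) we have $H_k^{(1+3\ep)/s}=o(\log Q_k)$. Then $\sum_m|\widehat\rho(m)|\exp(|m|^{1/s})<\infty$, and $\rho$ is of class $G^s$. Let $(\phi_t)$ be the time change defined by $\omega$ and $\rho$.

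We have $\pi_k(z)-\pi_{k-1}(z)=yb_k+\Psi_k(y)\lambda$, where $y=\ell_kz\in\T$ is uniformly distributed under Lebesgue measure. By the Borel--Cantelli lemma, for a.e.\ $z$ the bound \eqref{approx} holds for all large $k$. Hence $\pi_n$ converges a.e.\ to a map $\pi:\T^2\to\T^d$. Moreover
$$\partial_\omega\pi_n=(A_n\omega-\lambda)+\rho_n\lambda\to\rho\lambda$$
uniformly. By Lemma \ref{limit}, $\pi\circ\phi_t=\pi+t\lambda$. The linear flow on $\T^d$ is uniquely ergodic, so $\pi_*\mu$ is Haar measure.

It remains to check condition (1) of Lemma \ref{criterion}. Let $n=n_i$ with $i$ large. First,
$$\|\pi_n-A_nh_n\|\le\sup|S_n|\cdot|\lambda-A_n\omega|\le Q_n^{-1+o(1)}\le1/L_{n+1}.$$
Next, outside a set of $z$ whose measure tends to $0$, we have $\pi(z)\notin E_n$, and \eqref{approx} holds at $y=\ell_kz$ for all $k>n$. Fix such a $z$, and let $y_k\in D_k$ be the corresponding points $\bar y$. By \eqref{sparse} and Lemma \ref{block}(1),
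$$\Big\|\pi(z)-A_nh_n(z)-\sum_{k\in J_n}\xi_k(y_k)\Big\|\le\frac2{L_{n+1}}+\sum_{k>n}\frac2{L_k}+\sum_{k>n,\,k\notin J_n}a_k\le\delta_n.$$
Lemma \ref{block}(3) gives $\|\Theta_n(\pi z)-h_n(z)\|\le2H_n^{-6}$. By Bernstein's inequality,
$$\sup|\nabla S_n|=O\Big(\sum_{k\le n}q_kH_k^{1+3\ep}\Big)=O(H_n^3).$$
So \eqref{lip} yields $\|h_n^{-1}\Theta_n(\pi z)-z\|=O(H_n^{-3})$. By Lemma \ref{criterion}, $\pi$ is an isomorphism.
\end{proof}

\section{Proof of Theorem \ref{groups}}

Now the frequencies are not prescribed. They can be chosen during the construction, and no estimate of degrees is needed. The case of rank one is due to Guenais and Parreau \cite[Th\'eor\`eme 4]{GP}; the argument below covers it as well.

Characters are written additively, with values in $\T$. The dual $\widehat{\Gamma'}$ of a finitely generated subgroup $0\neq\Gamma'\subset\Gamma$ is a torus. Call a continuous homomorphism $A:\T^2\to\widehat{\Gamma'}$ \emph{good} if its dual $A^*:\Gamma'\to\Z^2$ is onto, or if $\Gamma$ has rank one and $A^*$ sends a generator of $\Gamma'$ to a primitive vector.

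\begin{lem}\label{lift}
Let $A:\T^2\to\widehat{\Gamma'}$ be good, let $\chi\in\Gamma$, and let $\Omega\subset\R^2\setminus\{0\}$ be open and nonempty. There are arbitrarily long primitive $p\in\Z^2$ such that $\R p$ meets $\Omega$ and $t\mapsto A(tp)$ lifts to an injective continuous homomorphism $v:\T\to\widehat{\Gamma''}$, for some finitely generated $\Gamma''\subset\Gamma$ containing $\Gamma'$ and $\chi$.
\end{lem}
\begin{proof}
We must extend $\gamma\mapsto A^*\gamma\cdot p$ to a homomorphism of $\Gamma''$ onto $\Z$. Note that if $a\in\Z^2$ is primitive, then for every large integer $M$ there is a primitive $p$ such that $a\cdot p=M$ and $\R p$ meets $\Omega$. Indeed, after a change of basis $a=(1,0)$, and the reduced fractions with denominator $M$ become dense in $\R$ as $M\to\infty$.

Suppose that $A^*$ is onto, and put $\Gamma''=\Gamma'+\Z\chi$. For primitive $p$ our homomorphism is already onto $\Z$. If $\chi$ has infinite order modulo $\Gamma'$, send $\chi$ to $0$. If it has order $m$, write $A^*(m\chi)$ as an integer multiple of a primitive $a$, take $M$ divisible by $m$, and send $\chi$ to $A^*(m\chi)\cdot p/m$.

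In the other case $\Gamma'=\Z\gamma$, and we take $a=A^*\gamma$. Since $\Gamma$ is not cyclic, there are arbitrarily large $M$ with $\chi\in\Z(\gamma/M)\subset\Gamma$. Put $\Gamma''=\Z(\gamma/M)$ and send $\gamma/M$ to $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{groups}]
Enumerate $\Gamma=\{\chi_1,\chi_2,\dots\}$, and also the rational lines through $0$ in $\R^2$. At stage $n$ we shall have:
\begin{itemize}
\item a finitely generated $\Gamma_n\subset\Gamma$ containing $\chi_1,\dots,\chi_n$, and an invariant metric on $K_n=\widehat{\Gamma_n}$;
\item a number $\eta_n>0$ and a good $A_n:\T^2\to K_n$ with $\eta_n$-dense image;
\item a vector $\omega_n$, interior to a set $\Omega_{n-1}$ and on none of the first $n$ rational lines;
\item a real trigonometric polynomial $S_n$ such that $\rho_n=1+\partial_{\omega_n}S_n$ satisfies $|\rho_n-1|\le\frac12-2^{-n-1}$.
\end{itemize}
We put $h_n(z)=z+S_n(z)\omega_n$, a diffeomorphism, and $\pi_n=A_n\circ h_n$. To start, take $\Gamma_0\cong\Z^2$ (or $\Z$, in rank one), a good surjective $A_0$, $\eta_0=1$, $S_0=0$ and any $\omega_0\in\Omega_{-1}=\R^2\setminus\{0\}$.

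\emph{Step 1: the new direction.} Choose $\zeta>0$ so that any two $3\zeta$-close points of $\T^2$ have $\eta_n$-close images under $A_n$ and $2^{-n}$-close images under $h_n^{-1}$. Choose a closed disc $\Omega_n\subset\Omega_{n-1}$ centred at $\omega_n$ and disjoint from the first $n$ rational lines. We take it so small that, for $\omega'\in\Omega_n$,
\begin{gather}
|\partial_{\omega'-\omega_n}S_n(z)|\le2^{-n-2}\quad\text{for }z\in\mathbb C^2,\ |\operatorname{Im}z|\le n,\label{c1}\\
\sup|S_n|\cdot|\omega'-\omega_n|\le\zeta,\qquad\sup|\partial_{\omega'-\omega_n}(\chi_i\circ\pi_n)|\le2^{-n}\quad(i\le n).\label{c2}
\end{gather}
Apply Lemma \ref{lift} to $A_n$, $\chi_{n+1}$ and the interior of $\Omega_n$. We obtain $\Gamma_{n+1}$, $v$ and $p$, where $|p|>1/\zeta$ and $p$ is on none of the first $n+1$ rational lines. Pick $\omega_{n+1}\in\R p$ interior to $\Omega_n$. Give $K_{n+1}$ an invariant metric for which the restriction map $r:K_{n+1}\to K_n$ is $1$-Lipschitz. The circle $\overline{\R p}$ is $\zeta/2$-dense in $\T^2$, so $r(v(\T))$ is $2\eta_n$-dense in $K_n$.

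\emph{Step 2: the approximate inverse.} Identify $K_{n+1}$ with $\T\times\T^j$ so that $v(t)=(t,0)$. Here $j=0$ exactly when $\Gamma$ has rank one. By the density just noted, there is $c:\T^j\to\T$, constant on the cubes of a fine grid, with $\dist(r(c(w),w),0)\le3\eta_n$ for all $w$. Put $\vartheta(t,w)=t-c(w)$. Then
\begin{equation}\label{retract}
\dist\big(r(x),A_n(\vartheta(x)p)\big)\le3\eta_n\quad\text{for all }x\in K_{n+1}.
\end{equation}
The map $G_{n+1}(x)=h_n^{-1}(\vartheta(x)p)$ is continuous almost everywhere. Choose $0<\eta_{n+1}\le\eta_n/2$ so that, for $x$ outside a set of Haar measure at most $2^{-n}$,
\begin{equation}\label{osc}
\dist(x,x')\le8\eta_{n+1}\ \Longrightarrow\ \|G_{n+1}(x)-G_{n+1}(x')\|\le2^{-n}.
\end{equation}

\emph{Step 3: the new conjugacy.} Complete $p$ to a basis $(p,p')$ of $\Z^2$, and put $\ell(tp+yp')=y$. Define
$$A_{n+1}(tp+yp')=(t,yb),\qquad b=(1,N,\dots,N^{j-1})\in\Z^j.$$
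This homomorphism is good, and its image is $\eta_{n+1}$-dense if the integer $N$ is large. We have
$$\vartheta(A_{n+1}z)p=z+g(\ell z),\qquad\text{where }g(y)=-yp'-c(yb)p.$$
Since $\overline{\R p}$ is $\zeta/2$-dense, there is a bounded measurable $F:\T\to\R$ with $\|g(y)+F(y)\omega_{n+1}\|\le\zeta$ for all $y$. Approximating $F$ in measure, we find a real trigonometric polynomial $\Psi$ with $\|g(y)+\Psi(y)\omega_{n+1}\|\le2\zeta$ outside a set of measure at most $2^{-n}$. Set $S_{n+1}=S_n+\Psi\circ\ell$.

As $\ell(\omega_{n+1})=0$, we have $\rho_{n+1}-\rho_n=\partial_{\omega_{n+1}-\omega_n}S_n$. By \eqref{c1}, the induction can continue. For the same reason $\ell\circ h_{n+1}=\ell$, so
$$\vartheta(\pi_{n+1}z)p=z+S_n(z)\omega_{n+1}+\Psi(\ell z)\omega_{n+1}+g(\ell z).$$
By \eqref{c2}, this point is $3\zeta$-close to $h_n(z)$ outside a set of Lebesgue measure at most $2^{-n}$. For such $z$, the choice of $\zeta$ and \eqref{retract} give
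\begin{equation}\label{step}
\|G_{n+1}(\pi_{n+1}z)-z\|\le2^{-n},\qquad\dist(r(\pi_{n+1}z),\pi_nz)\le4\eta_n.
\end{equation}

\emph{Step 4: the limit.} We may let the radii of the discs tend to $0$. Their common point $\omega$ lies on no rational line. By \eqref{c1}, $\rho_n$ converges to an entire function $\rho$, which has integral $1$ and satisfies $|\rho-1|\le1/2$ on $\T^2$. Let $(\phi_t)$ be the corresponding time change.

By \eqref{step} and the Borel--Cantelli lemma, for each $n$ the projections of $\pi_m$ to $K_n$ converge a.e.\ as $m\to\infty$, to a map $\pi^{(n)}$. Outside a set of Lebesgue measure at most $2^{1-n}$,
\begin{equation}\label{tail}
\dist(\pi^{(n)}z,\pi_nz)\le8\eta_n.
\end{equation}
The maps $\pi^{(n)}$ are compatible, so they define $\pi:\T^2\to\widehat\Gamma$.

For $\chi\in\Gamma_n$ put $\lambda_n(\chi)=A_n^*\chi\cdot\omega_n$. Then $\partial_{\omega_n}(\chi\circ\pi_n)=\lambda_n(\chi)\rho_n$. The maps $r\circ A_{n+1}$ and $A_n$ agree along $\R\omega_{n+1}$. Hence
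$$\lambda_{n+1}(\chi)-\lambda_n(\chi)=A_n^*\chi\cdot(\omega_{n+1}-\omega_n)=\int\partial_{\omega_{n+1}-\omega_n}(\chi\circ\pi_n)\,dz.$$
By \eqref{c2}, $\lambda_n$ converges pointwise to a homomorphism $\lambda:\Gamma\to\R$, and $\partial_\omega(\chi\circ\pi_n)\to\lambda(\chi)\rho$ uniformly. By Lemma \ref{limit}, $\pi$ intertwines $(\phi_t)$ with the translation flow on $\widehat\Gamma$ defined by $\lambda$.

Let $\chi\ne0$. Since the image of $A_n$ is $\eta_n$-dense and the restriction maps are $1$-Lipschitz, $\chi\circ A_n$ is nontrivial for large $n$. The Jacobian of $h_n$ is $\rho_n$, so
$$\int e(\chi\circ\pi_n)\rho_n\,dz=\int e(\chi\circ A_n)\,dz=0.$$
In the limit, $\int e(\chi\circ\pi)\,d\mu=0$. Thus the eigenfunction $e(\chi\circ\pi)$ is not constant, and $\lambda(\chi)\ne0$ by ergodicity. So $\lambda$ is injective. The translation flow is then uniquely ergodic, with group of eigenvalues $\lambda(\Gamma)\cong\Gamma$, and $\pi_*\mu$ is Haar measure.

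Finally, apply \eqref{osc} with $x=\pi^{(n+1)}z$ and $x'=\pi_{n+1}z$. Together with \eqref{step} and \eqref{tail}, it gives
$$\|G_{n+1}(\pi^{(n+1)}z)-z\|\le2^{1-n}$$
outside a set of $\mu$-measure $O(2^{-n})$. By Lemma \ref{criterion}, $\pi$ is an isomorphism.
\end{proof}

\end{document}
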